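\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[letterpaper,margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round,authoryear]{natbib}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\one}{\mathbf 1}
\newcommand{\step}[2]{\smallskip\noindent\textit{Step #1. #2.}}

\begin{document}

\title{Budget identities and the exact phase diagram of the Fisher--KPP equation with multiplicative white noise}
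\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We determine the long time behavior of
$\partial_tu=\frac12\partial_x^2u+\alpha u-F(u)+\beta u\xi$ on the real line, where $F$ is a convex absorption term and $\xi$ is space--time white noise. Nonzero solutions die out if and only if $\alpha\le\beta^4/24$. Above this threshold, exactly one invariant measure gives no mass to zero, and every nonzero solution synchronizes with the corresponding stationary solution. Compactly supported data invade the line at speed $\sqrt{2\alpha-\beta^4/12}$. We also show that the transition is continuous and bound the decay at the critical point. The proofs adapt a budget identity from the theory of forward Epstein--Zin utilities and hold for noise of any strength.
\end{abstract}

\section{Introduction}\label{sec:1}

This paper concerns the ergodic theory of stochastic reaction--diffusion equations in infinite volume and their transition into an absorbing state. We study nonnegative solutions of the It\^o equation
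\begin{equation}\label{eq:main}
\partial_tu=\tfrac12\partial_x^2u+\alpha u-F(u)+\beta u\,\xi,\qquad t>0,\ x\in\R,
\end{equation}
where $\xi$ is space--time white noise, $\alpha\in\R$ and $\beta>0$. The main examples are the Fisher--KPP term $F(u)=u^2$ and the Allen--Cahn term $F(u)=u^3$. We find the parameters for which solutions are absorbed at zero, classify the invariant measures for all parameter values, and compute the speed of invasion.

Equation \eqref{eq:main} is the basic model of the \textit{multiplicative noise} universality class of \citet{GMT96}; see also \citet{TGM97} and \citet{MH98}. Its logarithm is a Kardar--Parisi--Zhang (KPZ) interface below a soft wall. On this basis, the physics literature predicts a single continuous transition, located where the velocity of the free interface changes sign. A related noise-induced transition was observed numerically by \citet{ZTPS00}.

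The closest rigorous result known to us is due to \citet{KKMS23}. They work on a circle and allow nonlinear noise coefficients. They show that zero is the only invariant state when the noise is strong enough, and that the invariant measures form a segment when it is weak enough. Intermediate intensities are not covered. On a torus with spatially smooth noise, \citet{BR24} derive persistence from the positivity of the Lyapunov exponent. For a discrete relative of \eqref{eq:main}, the branching random walk in a space--time random environment, \citet{CY11} relate survival to the free energy of a directed polymer, and \citet{GM13} prove extinction at criticality. To our knowledge, the location of the transition for \eqref{eq:main}, the behavior at the critical point, and the classification of invariant measures for arbitrary noise strength have all remained open.

It is useful to recall the model without space,
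\begin{equation*}
du_t=(\alpha u_t-u_t^{1+p})\,dt+\beta u_t\,dW_t .
\end{equation*}
This is a Bernoulli equation, so $u^{-p}$ solves a linear one. A positive stationary solution exists exactly when the Lyapunov exponent $\alpha-\beta^2/2$ is positive, and then $\E u^p=\alpha-\beta^2/2$.

Three difficulties appear on the line. The first is that no power of $u$ solves a linear equation, and integer moments do not detect the threshold. The second is that linearization gives no conclusion at the critical point. The third is the lack of compactness. The ratio of two solutions need not be bounded in $x$, so the usual contraction arguments for concave monotone systems \citep[see][]{Chu02} do not apply. Even without noise, uniqueness of KPP steady states in unbounded domains is delicate \citep{BG22,MT25,RT26}.

Our starting point comes from portfolio theory. \citet[Sections~4.1 and~4.4]{BMZ26} reduce their forward Epstein--Zin utilities, by a Bernoulli substitution, to an equation of the form $d\Xi_t=(\chi_t-\check c_t)\Xi_t\,dt+\Xi_t\,dM_t$. Here $\check c$ is a consumption rate that depends on $\Xi$. They divide $\Xi$ by the fundamental solution $\mathcal E$ of the equation without consumption and obtain a decreasing \textit{budget},
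\begin{equation}\label{eq:BMZ}
B_t=\mathcal E_t^{-1}\Xi_t,\qquad \check c_t=-\frac{d}{dt}\log B_t .
\end{equation}
With constant coefficients, a stationary solution exists exactly when $\chi>0$, and it consumes at rate $\chi$. It is the only viable solution that keeps no residual part of its initial budget.

The Bernoulli substitution does not survive the addition of space, but \eqref{eq:BMZ} does. We replace $\mathcal E^{-1}$ by the Green's function $Z$ of the linear part of \eqref{eq:main}, and set
\begin{equation*}
B_s=\int_\R Z(t,x|s,y)\,u(s,y)\,dy,\qquad s\le t .
\end{equation*}
This budget decreases, and $-\frac{d}{ds}\log B_s$ is a weighted average of the absorption rate $F(u)/u$. The two factors in the integral depend on disjoint parts of the noise. This independence shows that the mean stationary absorption rate is at most the positive part of
\begin{equation}\label{eq:lambda}
\lambda=\alpha-\frac{\beta^4}{24},
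\end{equation}
which gives extinction up to and including the critical point. For $\lambda>0$, we show that the smallest positive stationary solution keeps no residual dependence on the size of its initial datum. We then deduce that it is also the largest one. The complete phase diagram is stated in Theorem~\ref{thm:main}.

\medskip
\noindent\textbf{Organization of the paper.} Section~\ref{sec:2} sets up the equation, constructs its largest stationary solution and states the main theorem. Section~\ref{sec:3} develops the budget identity and treats the case $\lambda\le0$. Section~\ref{sec:4} treats the case $\lambda>0$ and specializes the results to the Fisher--KPP and Allen--Cahn models. The pathwise solution theory and a block estimate are deferred to two appendices.

\section{The equation and its stationary solutions}\label{sec:2}

Let $\xi$ be a white noise on $\R^2$. We write $\cF_{s,t}$ for the completed $\sigma$-field generated by $\xi$ on $(s,t]\times\R$, and $\cF_t=\cF_{-\infty,t}$. The heat kernel is $\rho_t(x)=(2\pi t)^{-1/2}e^{-x^2/2t}$. Subscripts on $u$ denote time. The following assumption is in force throughout.

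\begin{assumption}\label{asm:F}
The function $F:[0,\infty)\to[0,\infty)$ is convex and $C^1$, with $F(0)=F'(0)=0$ and $F(u)>0$ for $u>0$. Moreover, $F(u)/u\to\infty$ as $u\to\infty$, and $F'(u)\le C(1+u^p)$ for some $C,p>0$.
\end{assumption}

The \emph{absorption rate} $g(u)=F(u)/u$, with $g(0)=0$, is then continuous, nondecreasing, and positive on $(0,\infty)$.

\subsection{The Green's function}

For $s<t$, let $Z(t,x|s,y)$ solve
\begin{equation}\label{eq:Z}
Z(t,x|s,y)=e^{\alpha(t-s)}\rho_{t-s}(x-y)+\beta\int_s^t\!\!\int_\R e^{\alpha(t-r)}\rho_{t-r}(x-z)Z(r,z|s,y)\,\xi(dr,dz).
\end{equation}
We set
\begin{equation*}
\widetilde Z(t,x|s,y)=\frac{Z(t,x|s,y)}{e^{\alpha(t-s)}\rho_{t-s}(x-y)},\qquad
Z_{s,t}h(x)=\int_\R Z(t,x|s,y)h(y)\,dy .
\end{equation*}
We let $Z_{t,t}$ be the identity, and write $Z^N_{s,t}=e^{-N(t-s)}Z_{s,t}$ for $N\in\R$. The next proposition lists the known facts about $Z$ that we use.

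\begin{proposition}\label{prop:Z}
There is a version of $Z$ with the following properties.
\begin{itemize}
\item[\rm(Z1)] Almost surely, $\widetilde Z$ extends to a continuous, strictly positive function on $\{s\le t\}$, and $Z_{r,t}Z_{s,r}=Z_{s,t}$ for all $s\le r\le t$. There is $\ell>0$ such that, for each $T>0$, the random variable
\begin{equation*}
\Theta_T=\sup_{-T\le s\le t\le T}\ \sup_{x,y\in\R}\ \frac{\widetilde Z(t,x|s,y)+\widetilde Z(t,x|s,y)^{-1}}{(1+|x|+|y|)^\ell}
\end{equation*}
is integrable.
\item[\rm(Z2)] The kernel $Z(t,\cdot|s,\cdot)$ is $\cF_{s,t}$-measurable. The law of the field $Z$ is invariant under space--time translations and under spatial reflection. The law of $\widetilde Z(t,x|s,y)$ depends only on $t-s$. It has mean one, and each of its moments is bounded for bounded $t-s$.
\item[\rm(Z3)] As $t\to\infty$, $t^{-1}\log Z(t,0|0,0)\to\lambda$ in probability, with $\lambda$ as in \eqref{eq:lambda}.
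\item[\rm(Z4)] There is $C_0>0$ such that $\E\,|\log Z_{0,t}1(0)-\lambda t|\le C_0\max(1,t)^{1/3}$ for all $t\ge0$.
\end{itemize}
\end{proposition}

Properties (Z1) and (Z2) are from \citet[Sections~2 and~3]{AJRS22}. The integrability of $\Theta_T$ follows by summing, over dyadic scales, their moment bounds for the suprema of $\widetilde Z^{\pm1}$ over boxes. Property (Z3) follows from \citet{ACQ11}. For large $t$, (Z4) follows by integrating the upper and lower tail bounds of \citet{CG20} for flat initial data. For bounded $t$, it follows from (Z1). The last two papers take $\alpha=0$ and $\beta=1$. The general case follows by the scaling $(t,x)\mapsto(\beta^4t,\beta^2x)$.

\subsection{The solution flow}

Let $\cH$ be the set of nonnegative Borel functions on $\R$ of at most polynomial growth. We call $h\in\cH$ \emph{nonzero} if it does not vanish almost everywhere. A Borel function of $(t,x)$ is \emph{tempered} if it is bounded by a polynomial in $x$ on each compact time interval. By (Z1), the operators $Z_{s,t}$ preserve polynomial growth, locally uniformly in $(s,t)$. We can therefore write \eqref{eq:main} pathwise, as
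\begin{equation}\label{eq:D}
u_t=Z_{s,t}h-\int_s^tZ_{r,t}F(u_r)\,dr,\qquad t\ge s .
\end{equation}

\begin{proposition}[Solution flow]\label{prop:flow}
Almost surely, for every $s\in\R$ and $h\in\cH$, equation \eqref{eq:D} has a unique nonnegative tempered solution $u_t=S_{s,t}h$. It has the following properties.
\begin{itemize}
\item[\rm(i)] It is continuous on $(s,\infty)\times\R$, and strictly positive there if $h$ is nonzero. Also, $S_{s,t}h\le Z_{s,t}h$ and $S_{r,t}S_{s,r}=S_{s,t}$.
\item[\rm(ii)] $S_{s,t}h_1-S_{s,t}h_2\le Z_{s,t}(h_1-h_2)^+$. In particular, $S_{s,t}$ is monotone.
\item[\rm(iii)] If $h$ is a random element of $\cH$ on an auxiliary probability space with expectation $\widehat\E$, and $\widehat\E h\in\cH$, then $\widehat\E S_{s,t}h\le S_{s,t}\widehat\E h$. In particular, $S_{s,t}$ is concave, and $S_{s,t}(\theta h)\ge\theta S_{s,t}h$ for $\theta\in[0,1]$.
\item[\rm(iv)] The map $S_{s,t}$ is $\cF_{s,t}$-measurable. For deterministic $h$, the field $S_{0,t}h$ is the unique nonnegative mild solution of \eqref{eq:main} with datum $h$ whose moments of all orders are tempered.
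\end{itemize}
\end{proposition}

\begin{proof}
See Appendix~\ref{app:A}.
\end{proof}

Random elements of $\cH$ are always taken jointly measurable in the sample point and the space variable. The flow defines a Markov process on the continuous elements of $\cH$, with the $\sigma$-field generated by point evaluations. An \emph{invariant measure} is an invariant probability measure of this process.

\begin{definition}
A \emph{stationary solution} is a nonnegative tempered random field $v$ on $\R^2$ such that $v_t$ is $\cF_t$-measurable, $v_t=S_{s,t}v_s$ for all $s\le t$, and the law of $(Z,v)$ is invariant under space--time translations.
\end{definition}

To construct one, set $K=2|\alpha|+1$ and $A=\sup_{u\ge0}(Ku-F(u))\in(0,\infty)$, and define
\begin{equation*}
w_t=A\int_{-\infty}^tZ^K_{r,t}1\,dr,\qquad \kappa_*=\E w_t(x)=\frac{A}{K-\alpha}.
\end{equation*}

\begin{proposition}[The largest stationary solution]\label{prop:upper}
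The field $w$ is tempered. As $s\downarrow-\infty$, $S_{s,t}w_s$ decreases to a stationary solution $\bar u_t\le w_t$. In particular, $m(t)=\E S_{0,t}w_0(0)$ decreases to $m=\E\bar u_0(0)$. For $h\in\cH$ and $u_t=S_{0,t}h$, we have
\begin{equation}\label{eq:dom}
u_t\le w_t+e^{-Kt}Z_{0,t}h
\end{equation}
and
\begin{equation}\label{eq:upper}
\E\bigl(u_t(x)-\bar u_t(x)\bigr)^+\le m(t/2)-m+e^{-t/2}(\rho_t*h)(x).
\end{equation}
\end{proposition}

\begin{proof}
See Appendix~\ref{app:A}.
\end{proof}

\subsection{The phase diagram}

Let $\bar\mu$ be the law of $\bar u_0$, and let $\delta_0$ be the point mass at the zero function. Both are invariant measures.

\begin{theorem}[Phase diagram]\label{thm:main}
Let Assumption~\ref{asm:F} hold, and set $\lambda=\alpha-\beta^4/24$. Let $h\in\cH$ and $u_t=S_{0,t}h$.
\begin{itemize}
\item[\rm(i)] \textit{Extinction.} If $\lambda\le0$, then $\bar u\equiv0$, and $\E u_t(x)\to0$ for every $x$. The only invariant measure is $\delta_0$.
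\item[\rm(ii)] \textit{Survival and uniqueness.} If $\lambda>0$, then $\bar u$ is strictly positive almost surely, and $\E g(\bar u_0(0))\le\lambda$. If $h$ is nonzero and $0<c<\sqrt{2\lambda}$, then
\begin{equation}\label{eq:sync}
\lim_{t\to\infty}\ \sup_{|x|\le ct}\E\,|u_t(x)-\bar u_t(x)|=0 .
\end{equation}
The invariant measures are exactly the measures $\theta\delta_0+(1-\theta)\bar\mu$ with $\theta\in[0,1]$.
\item[\rm(iii)] \textit{Speed of invasion.} If $\lambda>0$, $h$ has compact support and $c>\sqrt{2\lambda}$, then $\sup_{|x|\ge ct}\E u_t(x)\to0$.
\end{itemize}
\end{theorem}

The invariant measures are not assumed to be translation invariant or to have any moments. The bound on $\E g(\bar u_0(0))$ shows that $\bar u_0(0)\to0$ in probability as $\lambda\downarrow0$, so the transition is continuous.

\section{The budget identity and the extinction regime}\label{sec:3}

\subsection{The budget process}

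Let $u$ solve \eqref{eq:D} from time $0$, and fix $t>0$. For $0\le s\le t$, define
\begin{equation*}
B_s=Z_{s,t}u_s(0),\qquad \phi_s=Z_{s,t}1(0),
\end{equation*}
and, for $s<t$, the probability measure $\nu_s(dy)=\phi_s^{-1}Z(t,0|s,y)\,dy$. We write $\nu_s(f)$ for $\int f\,d\nu_s$. Applying $Z_{s,t}$ to the equation for $u_s$ gives
\begin{equation*}
B_s=B_0-\int_0^sZ_{r,t}F(u_r)(0)\,dr .
\end{equation*}
Thus $B$ is nonnegative, nonincreasing and absolutely continuous. For every $\varepsilon>0$,
\begin{equation}\label{eq:budget}
\log\frac{B_0+\varepsilon}{B_t+\varepsilon}=\int_0^t\frac{\nu_s(F(u_s))}{\nu_s(u_s)+\varepsilon/\phi_s}\,ds .
\end{equation}
This is the counterpart of \eqref{eq:BMZ}. The regularization by $\varepsilon$ removes the need for a lower bound on the final budget $B_t=u_t(0)$.

\subsection{A bound on the absorption rate}

For $\eta>0$, set $g_\eta(u)=F(u)/(u+\eta)$. This function is nondecreasing in $u$, and it increases to $g$ as $\eta\downarrow0$.

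\begin{proposition}[Budget inequality]\label{prop:budget}
Let $\lambda\ge0$ and $U_t=S_{0,t}w_0$. For all $t\ge1$, $\eta>0$ and $L>C_0$,
\begin{equation}\label{eq:budgetineq}
\Bigl(1-\frac{C_0}{L}\Bigr)\,\E g_\eta(U_t(0))\le\lambda+\frac{L+C_0}{t^{2/3}}+\frac1t\log\Bigl(1+\frac{\kappa_*}{\eta}\Bigr).
\end{equation}
Consequently, $\E g(\bar u_0(0))\le\lambda$.
\end{proposition}

\begin{proof}
We apply \eqref{eq:budget} to $u=U$, with $\varepsilon=\eta\exp(-Lt^{1/3})$.

\step{1}{The amount spent}
Let $\Gamma_s=\{\log\phi_s\ge-Lt^{1/3}\}$. Since $\lambda\ge0$, (Z4) and Markov's inequality give $\Pb(\Gamma_s)\ge1-C_0/L$. On $\Gamma_s$, we have $\varepsilon/\phi_s\le\eta$. The functions $u+\eta$ and $g_\eta(u)$ are nondecreasing, and their product is $F(u)$. Chebyshev's association inequality therefore gives
\begin{equation*}
\nu_s(F(U_s))\ge\bigl(\nu_s(U_s)+\eta\bigr)\,\nu_s(g_\eta(U_s)).
\end{equation*}
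Hence the integrand in \eqref{eq:budget} is at least $\one_{\Gamma_s}\nu_s(g_\eta(U_s))$.

The pair $(\Gamma_s,\nu_s)$ is $\cF_{s,t}$-measurable, so it is independent of $U_s$. For every $y$, the variable $U_s(y)$ has the law of $S_{-s,0}w_{-s}(0)$, which decreases in $s$. It follows that
\begin{equation*}
\E\bigl[\one_{\Gamma_s}\nu_s(g_\eta(U_s))\bigr]=\Pb(\Gamma_s)\,\E g_\eta(U_s(0))\ge\Bigl(1-\frac{C_0}{L}\Bigr)\E g_\eta(U_t(0)).
\end{equation*}

\step{2}{The amount available}
The left-hand side of \eqref{eq:budget} is at most $\log(1+B_0/\varepsilon)$. By independence, $\E[B_0\,|\,\cF_{0,t}]=\kappa_*\phi_0$. Jensen's inequality and (Z4) give
\begin{equation*}
\E\log\Bigl(1+\frac{B_0}{\varepsilon}\Bigr)\le\log\Bigl(1+\frac{\kappa_*}{\eta}\Bigr)+Lt^{1/3}+\E\log^+\phi_0
\le\log\Bigl(1+\frac{\kappa_*}{\eta}\Bigr)+(L+C_0)t^{1/3}+\lambda t .
\end{equation*}
Together with Step~1, this proves \eqref{eq:budgetineq}. Finally, $\E g_\eta(\bar u_0(0))\le\E g_\eta(U_t(0))$. We let $t\to\infty$, then $L\to\infty$, and then $\eta\downarrow0$.
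\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
If $\lambda=0$, Proposition~\ref{prop:budget} gives $\E g(\bar u_0(0))=0$, so $\bar u_0(0)=0$ almost surely. If $\lambda<0$, then
\begin{equation*}
\E[U_t(0)\,|\,\cF_{0,t}]\le\kappa_*Z_{0,t}1(0),
\end{equation*}
and the right-hand side tends to zero in probability by (Z4). Hence $U_t(0)\to0$ in probability, and again $\bar u_0(0)=0$ almost surely.

In both cases, stationarity and continuity give $\bar u\equiv0$, and \eqref{eq:upper} gives $\E u_t(x)\to0$. The finite-dimensional distributions of $u_t$ thus converge to those of $\delta_0$ for every $h$. Integrating over $h$ shows that every invariant measure equals $\delta_0$.
\end{proof}

\begin{remark}
\citet{GM13} prove critical extinction for their branching model by a block construction, which shows that survival is an open condition. The budget inequality avoids such a construction and is quantitative; see Corollary~\ref{cor:power}.
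\end{remark}

\section{The survival regime}\label{sec:4}

In this section $\lambda>0$, except in Section~\ref{sec:4-4}.

\subsection{Persistence and averaging over the initial datum}

We first need a lower bound that does not depend on the initial datum.

\begin{proposition}[Uniform persistence]\label{prop:persist}
Let $0<c<\sqrt{2\lambda}$. There is a function $\Delta_c:(0,\infty)\to[0,1]$, with $\Delta_c(\varepsilon)\to0$ as $\varepsilon\downarrow0$, that has the following property. For every $\cF_0$-measurable, almost surely nonzero random element $h$ of $\cH$, and every $\varepsilon>0$,
\begin{equation*}
\limsup_{t\to\infty}\ \sup_{|x|\le ct}\Pb\bigl(S_{0,t}h(x)<\varepsilon\bigr)\le\Delta_c(\varepsilon).
\end{equation*}
\end{proposition}

\begin{proof}
See Appendix~\ref{app:B}.
\end{proof}

The next lemma compares a random datum with a constant one, using only its one-point distributions. It replaces the uniform bound on the ratio of two solutions that is available on a compact domain. For a constant $\kappa>0$, let
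\begin{equation*}
a_T(\kappa)=\E\bigl[(S_{0,T}\kappa)(0)\bigr],\qquad a(\kappa)=\limsup_{T\to\infty}a_T(\kappa),\qquad a_0=\lim_{\kappa\downarrow0}a(\kappa).
\end{equation*}
The function $a$ is nondecreasing, and it is finite by \eqref{eq:dom}.

\begin{lemma}[Averaging]\label{lem:avg}
Let $h$ be an $\cF_s$-measurable random element of $\cH$, and let $T,\kappa>0$.
\begin{itemize}
\item[\rm(i)] If $\E h(y)\le\kappa$ for all $y$, then $\E S_{s,s+T}h(x)\le a_T(\kappa)$.
\item[\rm(ii)] For every $\theta\in[0,1]$,
\begin{equation*}
\E S_{s,s+T}h(x)\ge\theta a_T(\kappa)-e^{\alpha T}\int_\R\rho_T(x-y)\bigl(\theta\kappa-\E[h(y)\wedge\kappa]\bigr)^+dy .
\end{equation*}
\end{itemize}
\end{lemma}

\begin{proof}
The datum $h$ is independent of $\cF_{s,\infty}$. We may therefore fix the noise after time $s$ and integrate over $h$ alone. We denote this operation by a hat. Part (i) follows from Proposition~\ref{prop:flow}(ii) and (iii).

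For (ii), monotonicity allows us to assume that $h\le\kappa$. Let $v_t=S_{s,t}h$ and $V_t=S_{s,t}\kappa$, so that $v\le V$. Set $k=(g(V)-g(v))\,v$, which satisfies $0\le k\le F(V)$. Then
\begin{equation*}
v_t=Z_{s,t}h+\int_s^tZ_{r,t}\bigl(k_r-g(V_r)v_r\bigr)dr .
\end{equation*}
The potential $g(V)$ does not depend on $h$. Hence $D=\theta V-\hat v$ satisfies
\begin{equation*}
D_t=Z_{s,t}(\theta\kappa-\hat h)+\int_s^tZ_{r,t}\bigl(-\hat k_r-g(V_r)D_r\bigr)dr .
\end{equation*}
The comparison principle, Lemma~\ref{lem:comp}, gives $D_t\le Z_{s,t}(\theta\kappa-\hat h)^+$. We conclude by taking expectations at $t=s+T$ and using (Z2).
\end{proof}

\subsection{Uniqueness and synchronization}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
The bound on $\E g(\bar u_0(0))$ is part of Proposition~\ref{prop:budget}. Fix $0<c<c'<\sqrt{2\lambda}$, and write $\Delta=\Delta_{c'}$. We show that the mean of every nonzero solution is asymptotically at least $a_0$, and then that $a_0\ge m$.

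\step{1}{Positivity of $\bar u$}
Apply Proposition~\ref{prop:persist} to $h=w_0$. Since $S_{-t,0}w_{-t}(0)$ decreases to $\bar u_0(0)$, we obtain $\Pb(\bar u_0(0)<\varepsilon)\le\Delta(\varepsilon)$. Thus, almost surely, $\bar u_s(0)>0$ for every integer $s$. By Proposition~\ref{prop:flow}(i), $\bar u$ is strictly positive everywhere. In particular, $m>0$.

\step{2}{A lower bound for all nonzero data}
Let $h$ be as in Proposition~\ref{prop:persist}, and let $u_t=S_{0,t}h$. Fix $T,\kappa>0$, and set $\theta=1-\Delta(\kappa)$. Then
\begin{equation*}
\lim_{s\to\infty}\ \sup_{|y|\le c's}\bigl(\theta\kappa-\E[u_s(y)\wedge\kappa]\bigr)^+=0 .
\end{equation*}
We apply Lemma~\ref{lem:avg}(ii) to the datum $u_s$, with $s=t-T$. The positive part in the error term is at most $\kappa$, and $c's-ct\to\infty$. The error term therefore tends to zero uniformly for $|x|\le ct$, and
\begin{equation*}
\liminf_{t\to\infty}\ \inf_{|x|\le ct}\E u_t(x)\ge(1-\Delta(\kappa))\,a_T(\kappa).
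\end{equation*}
Taking the upper limit in $T$ and then letting $\kappa\downarrow0$ gives
\begin{equation}\label{eq:lower}
\liminf_{t\to\infty}\ \inf_{|x|\le ct}\E u_t(x)\ge a_0 .
\end{equation}

\step{3}{A positive stationary solution with mean at most $a_0$}
Let $\varepsilon\in(0,1)$. By concavity and monotonicity,
\begin{equation*}
\varepsilon\bar u_t\le S_{s,t}(\varepsilon\bar u_s)\le\bar u_t .
\end{equation*}
The flow property then shows that $S_{s,t}(\varepsilon\bar u_s)$ increases as $s\downarrow-\infty$. By dominated convergence in \eqref{eq:D}, its limit $u^\varepsilon$ is a stationary solution, with $\varepsilon\bar u\le u^\varepsilon\le\bar u$. Lemma~\ref{lem:avg}(i) gives $\E u_0^\varepsilon(0)\le a(\varepsilon m)$.

As $\varepsilon\downarrow0$, $u^\varepsilon$ decreases to a stationary solution $\underline u$, and
\begin{equation*}
\E\underline u_0(0)\le a_0 .
\end{equation*}
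Proposition~\ref{prop:persist}, applied to $h=u_0^\varepsilon$, and stationarity give $\Pb(u_0^\varepsilon(0)<\eta)\le\Delta(\eta)$ for all $\eta>0$. This bound does not depend on $\varepsilon$, so it passes to $\underline u$. Hence $\underline u_0(0)>0$ almost surely.

\step{4}{No residual dependence on the size of the datum}
For $M>0$, let $b_T(M)=\E S_{0,T}(M\underline u_0)(0)$. This function is concave in $M$. Step~3 gives $b_T(1)=\E\underline u_0(0)\le a_0$, while \eqref{eq:lower} gives $\liminf_Tb_T(1/2)\ge a_0$. For $M>1$, concavity yields
\begin{equation*}
b_T(M)\le b_T(1)+2(M-1)\bigl(b_T(1)-b_T(1/2)\bigr).
\end{equation*}
Therefore,
\begin{equation}\label{eq:residual}
\limsup_{T\to\infty}b_T(M)\le a_0\qquad\text{for every }M>1 .
\end{equation}

\step{5}{Comparison with $\bar u$}
Lemma~\ref{lem:avg}(i), applied to $h=\bar u_0$, gives $m\le a_T(m)$ for every $T$. Next, we apply Lemma~\ref{lem:avg}(ii) with
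\begin{equation*}
h=M\underline u_0,\qquad\kappa=m,\qquad\theta=m^{-1}\E\bigl[M\underline u_0(0)\wedge m\bigr].
\end{equation*}
The error term vanishes by spatial stationarity. Hence
\begin{equation*}
b_T(M)\ge\theta a_T(m)\ge\E\bigl[M\underline u_0(0)\wedge m\bigr].
\end{equation*}
By \eqref{eq:residual}, the right-hand side is at most $a_0$. Since $\underline u_0(0)>0$ almost surely, letting $M\to\infty$ gives $m\le a_0$.

\step{6}{Conclusion}
Let $h\in\cH$ be deterministic and nonzero. We have
\begin{equation*}
\E|u_t(x)-\bar u_t(x)|=2\,\E\bigl(u_t(x)-\bar u_t(x)\bigr)^++m-\E u_t(x).
\end{equation*}
On $\{|x|\le ct\}$, the function $\rho_t*h$ grows at most polynomially in $t$. The first term therefore tends to zero uniformly, by \eqref{eq:upper}. The supremum of $m-\E u_t(x)$ over this set has nonpositive upper limit, by \eqref{eq:lower} and Step~5. This proves \eqref{eq:sync}.

In particular, the finite-dimensional distributions of $u_t$ converge to those of $\bar\mu$. A continuous datum is either nonzero or identically zero, and the zero datum stays at zero. Integrating over $h$ shows that any invariant measure $\mu$ equals $\mu(\{0\})\delta_0+(1-\mu(\{0\}))\bar\mu$.
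\end{proof}

\begin{remark}
Lemma~\ref{lem:avg} plays the role that duality plays in the uniqueness arguments of \citet{Har76} and \citet{HW07}. For $F(u)=u^2$, equations of type \eqref{eq:main} are related to superprocesses in a random environment \citep{Myt96}. The proof above needs no dual process, and so it also covers $F(u)=u^3$.
\end{remark}

\subsection{The speed of invasion}

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
Suppose that $h$ vanishes outside $[-L,L]$, and set $\iota=\inf_{|y|\le L}Z(0,y|-1,0)>0$. The semigroup property gives
\begin{equation*}
u_t(x)\le Z_{0,t}h(x)\le\iota^{-1}\|h\|_\infty Z(t,x|-1,0).
\end{equation*}
By (Z2), the last factor has the law of $e^{-x^2/2(t+1)}Z(t+1,0|0,0)$. Since $c^2/2>\lambda$, (Z3) shows that $u_t(x)\to0$ in probability, uniformly for $|x|\ge ct$. By \eqref{eq:dom},
\begin{equation*}
\E u_t(x)\le\E\bigl[u_t(x)\wedge w_t(x)\bigr]+e^{-t}\|h\|_\infty .
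\end{equation*}
The variable $w_t(x)$ is integrable, and its law does not depend on $(t,x)$. The right-hand side therefore tends to zero uniformly for $|x|\ge ct$.
\end{proof}

\subsection{The Fisher--KPP and Allen--Cahn models}\label{sec:4-4}

\begin{corollary}\label{cor:power}
Let $F(u)=u^{1+p}$ with $p\ge1$. If $\lambda>0$, then $0<\E\bar u_0(0)\le\lambda^{1/p}$. If $\lambda=0$, then for every $h\in\cH$ and $x\in\R$ there is $C$ such that
\begin{equation*}
\E S_{0,t}h(x)\le Ct^{-2/(3p)},\qquad t\ge2 .
\end{equation*}
\end{corollary}

\begin{proof}
The first claim follows from Theorem~\ref{thm:main}(ii) and Jensen's inequality. For the second, take $L=2C_0$ and $\eta=\exp(-t^{1/3})$ in \eqref{eq:budgetineq}. Since $g\le2g_\eta+g(\eta)$, we obtain $m(t)^p\le\E U_t(0)^p\le Ct^{-2/3}$ for $t\ge1$. We conclude by \eqref{eq:upper}, in which now $\bar u\equiv0$.
\end{proof}

\begin{remark}
Consider, on the line, the normalization $\partial_t\psi=\partial_x^2\psi+\psi-F(\psi)+\sigma\psi\xi$ of \citet{KKMS23}. Rescaling space by $\sqrt2$ gives \eqref{eq:main} with $\alpha=1$ and $\beta=2^{-1/4}\sigma$. For both the Fisher--KPP and the Allen--Cahn term, the critical noise intensity is therefore
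\begin{equation*}
\sigma_c=48^{1/4}.
\end{equation*}
Solutions die out for $\sigma\ge\sigma_c$. For $\sigma<\sigma_c$, the speed of invasion is $2\sqrt{1-\sigma^4/48}$.
\end{remark}

\begin{remark}
Our method needs the noise coefficient to be linear in $u$, so it does not cover the nonlinear coefficients allowed by \citet{KKMS23} on the circle. The bounds in Corollary~\ref{cor:power} are one-sided. Simulations indicate faster decay \citep{TGM97}, and we do not determine the critical exponents.
\end{remark}

\appendix

\section{Pathwise solution theory and proofs for Section~\ref{sec:2}}\label{app:A}

We work on the event on which (Z1) holds and every $\Theta_T$ is finite. In the next two lemmas, $h$ is a real Borel function of polynomial growth, and $v,k,q$ are real tempered functions.

\begin{lemma}[Change of discount]\label{lem:shift}
For every $N\in\R$, the following two identities, each required for all $t\ge s$, are equivalent:
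\begin{equation*}
v_t=Z_{s,t}h+\int_s^tZ_{r,t}k_r\,dr,\qquad
v_t=Z^N_{s,t}h+\int_s^tZ^N_{r,t}(k_r+Nv_r)\,dr .
\end{equation*}
\end{lemma}

\begin{proof}
Assume the first identity, and fix $(t,x)$. By the semigroup property, $G_r=Z_{r,t}v_r(x)$ is absolutely continuous on $[s,t]$, with derivative $Z_{r,t}k_r(x)$. Integrating the derivative of $e^{-N(t-r)}G_r$ gives the second identity. For the converse, apply the same argument to the kernel $Z^N$ and the constant $-N$.
\end{proof}

\begin{lemma}[Comparison]\label{lem:comp}
If $q\ge0$ and $v_t=Z_{s,t}h+\int_s^tZ_{r,t}(k_r-q_rv_r)\,dr$ for all $t\ge s$, then
\begin{equation*}
v_t\le Z_{s,t}h^++\int_s^tZ_{r,t}k_r^+\,dr .
\end{equation*}
\end{lemma}

\begin{proof}
Fix $N>0$, and set
\begin{equation*}
e=k^++(q-N)^+|v|,\qquad v^*_t=Z_{s,t}h^++\int_s^tZ_{r,t}e_r\,dr\ge0 .
\end{equation*}
We have $k+(N-q)v\le e+Nv^+$. Applying Lemma~\ref{lem:shift} to both $v$ and $v^*$ shows that $D=(v-v^*)^+$ satisfies $D_t\le N\int_s^tZ_{r,t}D_r\,dr$. Iterating this inequality gives
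\begin{equation*}
D_t\le N^n\int_s^t\frac{(t-r)^{n-1}}{(n-1)!}\,Z_{r,t}D_r\,dr ,
\end{equation*}
which tends to zero as $n\to\infty$. Hence $v\le v^*$. We let $N\to\infty$, using dominated convergence and the fact that $q|v|$ is tempered.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:flow}]
\leavevmode

\step{1}{Comparison and uniqueness}
The difference of two nonnegative tempered solutions solves the equation of Lemma~\ref{lem:comp} with $k=0$. The potential $q$ is the difference quotient of $F$, which is nonnegative and tempered. This gives (ii) and uniqueness.

\step{2}{Existence and concavity}
For $N>0$, let $F_N(u)=\int_0^u(F'\wedge N)$ and $H_N(u)=Nu-F_N(u)$. The function $H_N$ is concave and nondecreasing, with $0\le H_N(u)\le Nu$. Define $u^0=0$ and
\begin{equation*}
u^{n+1}_t=Z^N_{s,t}h+\int_s^tZ^N_{r,t}H_N(u^n_r)\,dr .
\end{equation*}
These iterates increase in $n$. By Lemma~\ref{lem:shift}, they are bounded by $\varphi_t=Z_{s,t}h$, and their limit $u^{(N)}$ solves \eqref{eq:D} with $F_N$ in place of $F$. Since $F_N$ increases in $N$, Lemma~\ref{lem:comp} shows that $u^{(N)}$ decreases in $N$. Its limit $u\le\varphi$ solves \eqref{eq:D}, by dominated convergence.

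Each iterate satisfies the inequality in (iii), by induction and Jensen's inequality for $H_N$. By monotone convergence, so does $u^{(N)}$. Thus $\widehat\E u(h)\le\widehat\E u^{(N)}(h)\le u^{(N)}(\widehat\E h)$, and letting $N\to\infty$ proves (iii). The construction also gives the measurability in (iv), jointly with the datum.

\step{3}{Flow property, continuity and positivity}
The flow property follows from the semigroup property of $Z$ and uniqueness. For continuity, the part of the integral in \eqref{eq:D} over $[t-\eta,t]$ is $O(\eta)$, locally uniformly. The remaining terms are continuous by (Z1) and dominated convergence. Finally, $S_{s,r}(\varepsilon h)\le\varepsilon\varphi_r$ gives
\begin{equation}\label{eq:smalldata}
\varepsilon^{-1}S_{s,t}(\varepsilon h)\ge\varphi_t-\int_s^tZ_{r,t}\bigl(\varphi_r\,g(\varepsilon\varphi_r)\bigr)dr .
\end{equation}
The integral tends to zero as $\varepsilon\downarrow0$. If $h$ is nonzero and $t>s$, then $\varphi_t(x)>0$. Hence $S_{s,t}h(x)\ge S_{s,t}(\varepsilon h)(x)>0$ for small $\varepsilon$.

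\step{4}{Identification with the mild solution}
Let $k$ be predictable, with $\E k^2$ tempered, and set $v_t=Z_{0,t}h+\int_0^tZ_{r,t}k_r\,dr$. We integrate \eqref{eq:Z} against $h$ and against $k$. The stochastic Fubini theorem applies for two reasons: $k_r$ is $\cF_r$-measurable, and by (Z2) the stochastic integral in \eqref{eq:Z} has $L^2$ norm at most $C\rho_{t-s}(x-y)$ on bounded time intervals. It shows that $v$ is a mild solution of
\begin{equation*}
\partial_tv=\tfrac12\partial_x^2v+\alpha v+k+\beta v\xi,\qquad v_0=h .
\end{equation*}
By the usual Gronwall argument, it is the only one with tempered second moment.

The field $u_t=S_{0,t}h\le Z_{0,t}h$ has tempered moments of all orders, by (Z2) and Minkowski's inequality. Taking $k=-F(u)$ shows that it is a mild solution of \eqref{eq:main}.

Conversely, let $u$ be a nonnegative mild solution with such moments. Then $u$ is a modification of the field $v$ built from $k=-F(u)$. Hence, almost surely, $0\le u=v\le Z_{0,\cdot}h$ almost everywhere. It follows that $v$ is tempered, continuous for $t>0$ and nonnegative, and that it solves \eqref{eq:D}. By Step~1, $v_t=S_{0,t}h$.
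\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
By Tonelli's theorem,
\begin{equation}\label{eq:w}
w_t=Z^K_{s,t}w_s+A\int_s^tZ^K_{r,t}1\,dr,\qquad s\le t .
\end{equation}
Since $\E w_s(y)=\kappa_*$, almost surely $\int w_s(y)(1+y^2)^{-1}dy<\infty$ for every integer $s$. For $t\in[s+1,s+2]$, (Z1) gives $Z(t,x|s,y)(1+y^2)\le C(1+|x|)^{\ell+2}$, with a random constant $C$ that depends on $s$. Thus $w$ is tempered.

Apply Lemma~\ref{lem:shift} with $N=K$ to \eqref{eq:D}. Using $Ku-F(u)\le A$ and \eqref{eq:w}, we obtain
\begin{equation*}
S_{s,t}h\le w_t+Z^K_{s,t}(h-w_s).
\end{equation*}
This gives \eqref{eq:dom}, and also $S_{s,t}w_s\le w_t$. By the flow property and monotonicity, $S_{s,t}w_s$ decreases as $s\downarrow-\infty$. Its limit $\bar u$ solves \eqref{eq:D} between any two times, by dominated convergence. The construction is adapted and commutes with translations, so $\bar u$ is a stationary solution.

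Finally, \eqref{eq:dom} at time $t/2$ and Proposition~\ref{prop:flow}(ii) give
\begin{equation*}
u_t-\bar u_t\le\bigl(S_{t/2,t}w_{t/2}-\bar u_t\bigr)+e^{-Kt/2}Z_{0,t}h .
\end{equation*}
Both terms on the right are nonnegative. Taking expectations and using $\alpha-K/2\le-1/2$ proves \eqref{eq:upper}.
\end{proof}

\section{The block estimate and uniform persistence}\label{app:B}

We restrict the solution to a chain of space--time blocks whose growth factors have positive logarithmic mean. A similar device is used for branching random walks by \citet{CY11}. Throughout, $I=[-1,1]$ and $0<c<\sqrt{2\lambda}$.

\begin{proof}[Proof of Proposition~\ref{prop:persist}]
\leavevmode

\step{1}{The linear growth factor}
For integers $j<n$, let
\begin{equation*}
\zeta_{j,n}=\inf_{x\in cn+I}Z_{j,n}\one_{cj+I}(x).
\end{equation*}
This array is stationary, and $\zeta_{i,n}\ge\zeta_{i,j}\zeta_{j,n}$ for $i<j<n$. Its logarithms are integrable by (Z1), and $\E\log\zeta_{0,n}\le\alpha n$ by Jensen's inequality. By Kingman's theorem, $n^{-1}\log\zeta_{0,n}$ converges almost surely to a limit with mean $\sup_nn^{-1}\E\log\zeta_{0,n}$.

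To bound this limit from below, we write $\zeta_{0,n+2}\ge Q_nJ_n\zeta_{0,1}$, where
\begin{equation*}
Q_n=\inf_{x,z\in I}Z\bigl(n+2,c(n+2)+x\,\big|\,n+1,c(n+1)+z\bigr)
\end{equation*}
and
\begin{equation*}
J_n=\int_{I\times I}Z\bigl(n+1,c(n+1)+z\,\big|\,1,c+z'\bigr)\,dz\,dz' .
\end{equation*}
The variable $Q_n$ is positive, and its law does not depend on $n$. By (Z2), the integrand of $J_n$ has the law of $e^{-(cn+z-z')^2/2n}Z(n,0|0,0)$.

Fix $\eta>0$. By (Z3), the probability that this integrand is smaller than $e^{(\lambda-c^2/2-\eta)n}$ tends to zero, uniformly in $(z,z')$. By Fubini's theorem and Markov's inequality, with probability tending to one, it is at least this large on half of $I\times I$. The limit in Kingman's theorem is therefore at least $\lambda-c^2/2>0$. We fix an integer $T$ such that $\zeta=\zeta_{0,T}$ satisfies $\E\log\zeta>0$.

\step{2}{The nonlinear growth factor}
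For $\varepsilon\in(0,1]$, let
\begin{equation*}
\zeta^{(\varepsilon)}=\varepsilon^{-1}\inf_{x\in cT+I}S_{0,T}(\varepsilon\one_I)(x)\le\zeta .
\end{equation*}
By concavity, $\zeta^{(\varepsilon)}$ increases as $\varepsilon\downarrow0$. Set
\begin{equation*}
\varphi_r=Z_{0,r}\one_I,\qquad R=\sup_{x\in cT+I}\int_0^TZ_{r,T}\bigl(\varphi_r^{1+p}\bigr)(x)\,dr .
\end{equation*}
By (Z1), $R\le C\Theta_T^{2+p}$ for a deterministic constant $C$. By Assumption~\ref{asm:F}, for each $\eta\in(0,1/T)$ there is $C_\eta$ such that $g(u)\le\eta+C_\eta u^p$. Since $Z_{r,T}\varphi_r=\varphi_T$, inequality \eqref{eq:smalldata} gives
\begin{equation*}
\zeta^{(\varepsilon)}\ge(1-\eta T)\zeta-C_\eta\varepsilon^pR .
\end{equation*}
Hence $\zeta^{(\varepsilon)}\uparrow\zeta$.

This inequality holds pathwise for all $\varepsilon$ at once. We may therefore take $\eta=1/(4T)$ and the random value
\begin{equation*}
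\varepsilon_*=\min\Bigl(1,\bigl(\zeta/(4C_\eta R)\bigr)^{1/p}\Bigr).
\end{equation*}
By monotonicity of the flow, $\zeta^{(1)}\ge\varepsilon_*\zeta^{(\varepsilon_*)}\ge\varepsilon_*\zeta/2$. Thus $\log\zeta^{(1)}$ is integrable. By monotone convergence, there is a deterministic $\varepsilon_0>0$ with $\E\log\zeta^{(\varepsilon_0)}>0$.

\step{3}{Iteration}
Let $u_t=S_{0,t}h$, and take $t\ge T+1$ and $|x|\le ct$. Set $n=\lfloor(t-1)/T\rfloor$ and $t_j=t-(n-j)T$ for $0\le j\le n$, so that $t_0\in[1,1+T]$. Put $x_n=x$. For $j<n$, obtain $x_j$ from $x_{j+1}$ by a step of length $cT$ in the direction of the origin, or to the right if $x_{j+1}=0$. Then $|x_0|\le c(1+T)$. Define
\begin{equation*}
Y_j=\inf_{x_j+I}u_{t_j},\qquad
\zeta_j=\varepsilon_0^{-1}\inf_{x_{j+1}+I}S_{t_j,t_{j+1}}\bigl(\varepsilon_0\one_{x_j+I}\bigr).
\end{equation*}
By (Z2), the $\zeta_j$ are independent copies of $\zeta^{(\varepsilon_0)}$. Monotonicity and concavity give
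\begin{equation*}
Y_{j+1}\ge\zeta_j\min(Y_j,\varepsilon_0).
\end{equation*}
With $\Sigma_j=\log\zeta_{n-1}+\dots+\log\zeta_{n-j}$, this Lindley recursion yields
\begin{equation*}
\log u_t(x)\ge\log Y_n\ge\min\Bigl(\log\varepsilon_0+\min_{1\le j\le n}\Sigma_j,\ \log Y_0+\Sigma_n\Bigr).
\end{equation*}
The variable $Y_0$ is at least the minimum of $u$ over $[1,1+T]\times\{|y|\le c(1+T)+1\}$. This minimum is almost surely positive and does not depend on $(t,x)$. By the law of large numbers, $\log Y_0+\Sigma_n\to\infty$ in probability as $t\to\infty$, uniformly in $x$.

Let $(\Sigma'_j)_{j\ge1}$ be a random walk whose steps have the law of $\log\zeta^{(\varepsilon_0)}$. The asserted bound holds with
\begin{equation*}
\Delta_c(\varepsilon)=\Pb\Bigl(\inf_{j\ge1}\Sigma'_j<\log(\varepsilon/\varepsilon_0)\Bigr).
\end{equation*}
The walk has positive drift, so its infimum is finite almost surely. Hence $\Delta_c(\varepsilon)\to0$ as $\varepsilon\downarrow0$.
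\end{proof}

\end{document}
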